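# The most negative truncations of $L(1,\chi)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimum of $\sum_{n\le x}f(n)/n$ over completely multiplicative $f:\mathbb N\to[-1,1]$ is
$$-\frac{\exp\big((\kappa+o(1))(\log\log x)^{2/3}\big)}{\log x},$$
and we identify the constant $\kappa\in(0,\infty)$. This answers a question of Granville and Soundararajan. We also find the threshold above which the mean values of all non-negative divisor-bounded multiplicative functions vary slowly, and the exact power of $\log x$ by which Goldmakher's conjecture fails.

## 1. Introduction

Write
$$L_f(x)=\sum_{n\le x}\frac{f(n)}n,\qquad \tilde M_f(x)=\frac1x\sum_{n\le x}f(n),\qquad u=\log x,\qquad J=\log\log x,$$
and let $\lambda$ be the Liouville function.

Mangerel [M] disproved Goldmakher's conjectured upper bound for $L_f(x)$ by producing a peak of the Dirichlet series of $1*f$ away from the real axis. For real $f$ such peaks cannot dominate, but they can change the sign of $L_f(x)$. We determine how far this can go.

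Let $\delta(x)$, $\delta_0(x)$, $\delta_1(x)$ be the minima of $L_f(x)$ over completely multiplicative $f$ with values in $[-1,1]$, $\{0,\pm1\}$, $\{\pm1\}$ respectively. Thus $\delta_0(x)$ is the most negative truncation of $L(1,\chi)$ at $x$ over quadratic characters $\chi$.

**Previous results.** Haselgrove [H] showed that Turán's sum $L_\lambda(x)$ takes negative values. Granville and Soundararajan [GS] proved
$$-(\log\log x)^{-3/5}\le\delta(x)\le\delta_0(x)\le\delta_1(x)\le -c/\log x$$
and asked for the asymptotic nature of these functions. Kerr and Klurman [KK] improved the power of $\log\log x$. The best known lower bound, due to Klurman and Mangerel [KM], is
$$\delta(x)\ge -c(\log x)^{2/\pi-1}.$$
They pose the determination of the exponent of $\log x$ as an open problem. For $\pm1$-valued $f$ satisfying the extra hypothesis $\sum_{x^{1/v}<p\le x,\ f(p)=1}1/p\ge1+\varepsilon$, they prove [KM, Cor. 2.2]
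$$L_f(x)\ge-c_1u^{-1}\exp\big(c_2J^{2/3}(v\log(vJ))^{1/3}\big).$$
The upper bound $-c/\log x$ had not been improved.

**New results.** Let $f:\mathbb N\to[-1,1]$ be completely multiplicative, with $f(p)=-1$ for all but finitely many $p$, and let $F$ be its Dirichlet series. Let $\beta_f$ be the infimum of the $\beta>0$ such that
$$F'(1)+2\operatorname{Re}\sum_{n\ge1}\frac{F(1+int)}{int}\,e^{-\beta n^2/2+in\theta}\ge0\qquad\text{for all }t>0,\ \theta\in\mathbb R.$$
For $f=\lambda$ we have $F(s)=\zeta(2s)/\zeta(s)$. Put $\beta_*=\sup_f\beta_f$ and
$$\kappa(\beta)=(12\beta/\pi^2)^{1/3}.$$

**Theorem 1.** *We have $0<\beta_\lambda\le\beta_*<\infty$. As $x\to\infty$,*
$$\delta(x)=-\frac{\exp\big((\kappa(\beta_*)+o(1))(\log\log x)^{2/3}\big)}{\log x}.$$
*The same formula holds for $\delta_0(x)$ and $\delta_1(x)$, with $\beta_\lambda$ in place of $\beta_*$.*

So the exponent of $\log x$ is $-1$, but $\delta_1(x)\log x\to-\infty$. We do not evaluate the constants numerically, nor decide whether $\beta_*=\beta_\lambda$.

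**Theorem 2.** *Fix $w>1$.*

*(a) For each $\varepsilon>0$ there is $C$ such that, for all large $x$ and all multiplicative $g$ with $0\le g(n)\le d(n)$,*
$$|\tilde M_g(x/w)-\tilde M_g(x)|\le\varepsilon\tilde M_g(x)+u^{-1}\exp(CJ^{2/3}).\tag{1}$$
*If $g=1*f$ with $f:\mathbb N\to[-1,1]$ completely multiplicative, the same bound holds for $|L_f(x)-\tilde M_g(x)|$.*

*(b) For each $C$ there is $\varepsilon>0$ such that, for every large $x$, (1) fails for the indicator function of the integers composed of some set of primes.*

In particular, let $\Psi(x;\mathcal P)$ count the integers up to $x$ composed of an arbitrary set of primes $\mathcal P$. Then $\Psi(x;\mathcal P)\sim2\Psi(x/2;\mathcal P)$ whenever $\Psi(x;\mathcal P)\ge(x/\log x)\exp(C(x)J^{2/3})$ with $C(x)\to\infty$, and no bounded $C(x)$ suffices.

Finally, let $\mathbb D(f,1;x)^2=\sum_{p\le x}(1-\operatorname{Re}f(p))/p$, and let $\lambda_0=0.8221\ldots$ solve $\frac1{2\pi}\int_0^{2\pi}|e^{i\theta}-\lambda_0|\,d\theta=2-\lambda_0$. Goldmakher [G] conjectured that the ratio below is bounded, and [M] shows that it is unbounded.

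**Theorem 3.** *The maximum of $|L_f(x)|\big/\big(1+(\log x)e^{-\mathbb D(f,1;x)^2}\big)$ over completely multiplicative $f$ with $|f|\le1$ is $(\log x)^{1-\lambda_0+o(1)}$.*

The upper bound in Theorem 3 follows from Granville and Mangerel [GM]. The lower bound is new.

**The method.** The function $L_f(e^v)$ is essentially $L_\lambda(e^v)$ convolved with a compound Poisson measure whose jumps are $\log p$. Suppose that $f(p)=1$ when $t\log p$ is within $a$ of $2\pi\mathbb Z$, and $f(p)=-1$ otherwise. The measure then has mass about $e^{2aJ/\pi}$, and its phase has variance about $2a^3J/3\pi$. Haselgrove's negative values survive up to $a\asymp J^{-1/3}$.

The main work is to show that nothing does better, with no hypothesis on the large primes. We localise each large $\log p$ to an interval. An entropy argument then shows that each configuration of intervals either has very small weight or obeys a local limit theorem with a strictly positive periodic profile. In the second case its contribution is positive.

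## 2. Two general theorems

Let $\Delta_v$ be the unit mass at $v$. For a finite measure $\mu$, let $\|\mu\|$ be its total variation and put $\operatorname{Exp}\mu=\sum_{k\ge0}\mu^{*k}/k!$. A *prime measure* is a measure
$$\mu=\sum_{p\le x}b_p\Delta_{\log p},\qquad 0\le b_p\le 2/p.$$

A *kernel* is a real measurable function $A$, vanishing on $(-\infty,0)$, with $|A(v)|\le Ce^{-c\sqrt v}$ and $\int A\ge c$ for some $c,C>0$. A family of kernels is *admissible* if $c,C$ are uniform and the family is relatively compact in $L^1$.

Put $\hat A(t)=\int A(v)e^{-itv}dv$. Let $\gamma_\beta(\theta)=\sum_{n\in\mathbb Z}e^{-\beta n^2/2+in\theta}>0$ be the heat kernel on the circle, where convolution uses $d\theta/2\pi$. Define
$$H_A(\beta,t,\theta)=\int A(v)\gamma_\beta(\theta-tv)\,dv=\sum_{n\in\mathbb Z}\hat A(nt)e^{-\beta n^2/2+in\theta},$$
$$\beta(A)=\inf\{\beta>0:\ H_A(\beta,t,\theta)\ge0\text{ for all real }t,\theta\}.$$
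Since $\gamma_\beta*\gamma_{\beta'}=\gamma_{\beta+\beta'}$, we have $H_A\ge0$ for all $\beta>\beta(A)$. For large $\beta$ the term $n=0$ dominates, so $\beta(A)$ is bounded in terms of $\|A\|_1/\int A$.

**Theorem 4.** *Let $\mathcal A$ be admissible, $\beta=\sup_{A\in\mathcal A}\beta(A)$, and $\kappa>\kappa(\beta)$. For all large $x$, all $A\in\mathcal A$ and all prime measures $\mu$,*
$$u^3\int_{u-u^{-3}}^u(A*\operatorname{Exp}\mu)(v)\,dv\ge-u^{-1}\exp(\kappa J^{2/3}).$$

**Theorem 5.** *Let $A$ be a kernel with variation $O(1+v)$ on $[0,v]$. Let $0<\beta<\beta(A)$ and $D\in\{1,2\}$. For every large $x$ there is a set of primes $\mathcal P\subset(J,x]$ such that*
$$\sum_{n\le x}\frac{h_{\mathcal P}(n)}nA(u-\log n)\le-u^{-1}\exp\Big(\big((3D^2\beta/\pi^2)^{1/3}+o(1)\big)J^{2/3}\Big).$$
*Here $h_{\mathcal P}$ is multiplicative, with $h_{\mathcal P}(p^k)=D\,1_{p\in\mathcal P}$ for $k\ge1$.*

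We record some simple facts. First,
$$v\cdot\operatorname{Exp}\mu=(v\mu)*\operatorname{Exp}\mu.\tag{2}$$
For a prime measure, $v\mu$ has bounded mass on unit intervals. Hence $\operatorname{Exp}\mu([v,v+1])\ll e^{\|\mu\|}/(1+v)$ for $v\ge 0$, and so
$$|(A*\operatorname{Exp}\mu)(v)|\ll e^{\|\mu\|}/(1+v).\tag{3}$$

If $\mu$ is supported in $[0,Y]$, Mertens' theorem gives $\int e^{v/Y}d\operatorname{Exp}|\mu|=\exp\int e^{v/Y}d|\mu|\ll e^{\|\mu\|}$. Therefore
$$|(A*\operatorname{Exp}\mu)(v)|\ll e^{\|\mu\|}\big(e^{-v/2Y}+e^{-c\sqrt{v/2}}\big).\tag{4}$$
This uses only the decay of $A$, and holds for complex $b_p$ with $|b_p|\le2/p$.

Next, let $\phi$ be $2\pi$-periodic with mean $\bar\phi$, and with supremum norm and variation over a period at most $B$. For $0<t\le t_1$ and $y\ge e^{1/t}$, the prime number theorem and partial summation give (see [HT, Lemma 30.1])
$$\sum_{e^{1/t}<p\le y}\frac{\phi(t\log p)}p=\bar\phi\log(t\log y)+O_{t_1}(B).\tag{5}$$

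Finally, given $t$, let $\alpha(v)\in(-\pi,\pi]$ be congruent to $tv$ modulo $2\pi$. Consider a sequence of pairs $(t,\mu)$ with $\mu\ge0$, $\sup_{\operatorname{supp}\mu}|\alpha|\to0$ and $\int\alpha^2d\mu\to\beta>0$. Put $m=\int\alpha\,d\mu$. For every fixed continuous $2\pi$-periodic $\Theta$, uniformly in $\theta$,
$$e^{-\|\mu\|}\int\Theta(\theta+m-tv)\,d\operatorname{Exp}\mu(v)\to(\Theta*\gamma_\beta)(\theta).\tag{6}$$
Indeed, for $\Theta(\theta)=e^{in\theta}$ the left side is $e^{in\theta}\exp\int(e^{-in\alpha}-1+in\alpha)\,d\mu$. The general case follows by uniform approximation.

## 3. A local limit theorem

The entropy of a random variable with density $F$ is $-\int F\log F$. The use of sums of frequencies in the next lemma goes back to Halász's work on concentration functions [Ha].

**Lemma 6.** *There are absolute constants $c_0,C>0$ with the following property. Let $X$ have a bounded density $F$, supported in an interval of length $1$, with entropy at least $\log a$, where $0<a\le1$. Let $0<s\le c_0/\log(e/a)$. Then any $1$-separated set of reals $\xi$ satisfying $1-|\mathbb Ee^{i\xi X}|^2\le s$ has at most $1+C\sqrt s/a$ elements.*

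*Proof.* Let $\xi_1<\dots<\xi_N$ be such frequencies, with $N\ge2$. Choose unimodular $c_j$ with $\mathbb E|1-c_je^{i\xi_jX}|^2\le2s$.

For an integer $\ell\ge1$, the numbers $(\ell-m)\xi_j+m\xi_{j+1}$, with $0\le m<\ell$ and $1\le j<N$, are $\ell(N-1)$ frequencies that are $1$-separated. Let $P(v)$ be the average of the corresponding products $(c_je^{i\xi_jv})^{\ell-m}(c_{j+1}e^{i\xi_{j+1}v})^m$.

The triangle inequality gives $\mathbb E|1-P(X)|^2\le2\ell^2s$. By the mean value theorem for separated frequencies, the integral of $|P|^2$ over an interval of length $1$ is $O(1/\ell(N-1))$. Splitting according to whether $|P(X)|<1/2$, we get for $b>0$
$$\mathbb P(F(X)\le b)\ll\ell^2s+\frac b{\ell(N-1)}.$$

Put $B=(N-1)/\sqrt s$, and for $v\ge0$ take $b=Be^{-v}$ and $\ell=\lceil s^{-1/2}e^{-v/3}\rceil$. Then $\mathbb P(F(X)\le Be^{-v})\ll e^{-2v/3}+s$. This probability is also trivially at most $Be^{-v}$. Hence
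$$\log(Ba)\le\mathbb E\log\frac B{F(X)}\le\int_0^\infty\mathbb P(F(X)\le Be^{-v})\,dv\le C_1(1+s\log B).$$
Write $\log B=\log(Ba)+\log(1/a)$. If $C_1c_0\le1/2$, it follows that $Ba\ll1$. ∎

**Proposition 7.** *Fix $\eta\in(0,1)$ and let $J\to\infty$ through a sequence. For each $J$, let $X_1,\dots,X_k$, with $k\le J^2$, be independent variables of mean zero. Suppose that each is supported in an interval of length $1$ and has density at most $J^4$. Suppose also that, for some $r\ge\sqrt J$, at least $r$ of them have entropy at least $\log(\eta/\sqrt r)$.*

*Let $\sum X_j$ have variance $\sigma^2$ and continuous density $\Phi$. Then along a subsequence there are reals $\omega,c$ depending on $J$, and a fixed continuous $2\pi$-periodic function $\Theta>0$, such that*
$$\sup_{|w|\le1/J}|\sigma\Phi(w)-\Theta(\omega w-c)|\to0.$$

*Proof.* Implied constants may depend on $\eta$. A variable of entropy at least $\log a$ has variance at least $a^2/2\pi e$. Hence $1\ll\sigma\le J$.

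*Step 1: counting frequencies.* Let $\varphi_j$ be the characteristic function of $X_j$, and $\varphi=\prod\varphi_j$. With $X_j^*$ an independent copy of $X_j$, put
$$\psi(\xi)=\sum_j(1-|\varphi_j(\xi)|^2)=\sum_j\mathbb E\big(1-\cos\xi(X_j-X_j^*)\big).$$
Then $|\varphi|^2\le e^{-\psi}$, the function $\sqrt\psi$ is even and subadditive, and
$$\psi(\xi)\le\sigma^2\xi^2\quad(\xi\in\mathbb R),\qquad\psi(\xi)\gg\sigma^2\xi^2\quad(|\xi|\le\pi).\tag{7}$$
We claim that, for $1\le\Lambda\le\log^2J$,
$$\text{every $1$-separated subset of }\{\psi\le\Lambda\}\text{ has }O(\sqrt\Lambda)\text{ elements.}\tag{8}$$
Take a finite such set. By averaging, one of the $r$ variables of large entropy satisfies $1-|\varphi_j|^2\le2\Lambda/r$ on at least half of it. Now Lemma 6, with $s=2\Lambda/r$ and $a=\eta/\sqrt r$, gives (8).

By (7) and subadditivity, $\{\psi\le\Lambda\}$ lies within $O(\sqrt\Lambda/\sigma)$ of a maximal $1$-separated subset. So it has measure $O(\Lambda/\sigma)$. Where $\psi>\log^2J$, we use $|\varphi|\le|\varphi_1\varphi_2|e^{1-\psi/2}$ and Plancherel's bound $\int|\varphi_1\varphi_2|\ll J^4$. Thus, for fixed $\Lambda\ge1$,
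$$\sigma\int_{\psi>\Lambda}|\varphi|\ll\Lambda e^{-\Lambda/2}+o(1).\tag{9}$$

*Step 2: there is at most one basic frequency.* Fix a nonprincipal ultrafilter on the sequence. In the rest of the proof, limits in $J$ and the words "bounded" and "eventually" refer to this ultrafilter.

Let $\Gamma$ be the group of real sequences $\xi=(\xi_J)$ with $\psi(\xi)$ bounded, with the seminorm $\lim\sqrt{\psi(\xi)}$. Let $\Gamma_0$ be the subgroup on which $\sigma\xi$ is bounded. Then $\Gamma/\Gamma_0$ is torsion-free. By (7), representatives of distinct classes are eventually $1$-separated. So by (8), only $O(L)$ classes have quotient seminorm less than $L$, for each $L\ge1$.

Two independent classes would produce $\gg L^2$ such classes, so the rank is at most one. Suppose that there is a nonzero class $e$. A cyclic subgroup containing $\mathbb Ze$ with index $q$ has $\gg_e qL$ classes of seminorm less than $L$, once $L$ is large. Hence $q$ is bounded, and $\Gamma/\Gamma_0$ is cyclic.

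If the quotient is trivial, put $\omega=0$ and $\mathcal N=\{0\}$. Otherwise let $\omega$ represent a generator and put $\mathcal N=\mathbb Z$. For each fixed $\Lambda$ and all sufficiently large fixed $L$, eventually
$$\{\psi\le\Lambda\}\subset\bigcup_{n\in\mathcal N,\ |n|\le L}[n\omega-L/\sigma,\ n\omega+L/\sigma].\tag{10}$$
If not, we could select points of $\{\psi\le\Lambda\}$ for which the required $L$ tends to infinity. They would form an element of $\Gamma$ outside $\mathbb Z\omega+\Gamma_0$. The intervals in (10) are eventually disjoint.

*Step 3: a Gaussian factor.* Reduce $\omega X_j-\arg\varphi_j(\omega)$ modulo $2\pi$ into $(-\pi,\pi]$, and subtract the mean. This gives a variable $Y_j$ with $\mathbb EY_j^2\ll1-|\varphi_j(\omega)|^2$. For some real $c$,
$$\omega\sum X_j\equiv c+\sum Y_j\pmod{2\pi}.$$
Put $U_j=(X_j/\sigma,Y_j)$, omitting the second coordinate if $\mathcal N=\{0\}$. Since $\sum\mathbb E|U_j|^2$ is bounded, $\sum U_j$ has a limit law $\rho$. Its characteristic function $\chi$ satisfies
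$$e^{-inc}\varphi(n\omega+y/\sigma)\to\chi(y,n)\qquad(n\in\mathcal N),\tag{11}$$
locally uniformly in $y$. We show that $\rho$ has a nondegenerate Gaussian convolution factor.

Let $\epsilon=1/\log J$ if $\sigma$ is bounded, and $\epsilon=\max(1/\sigma,1/\log J)$ otherwise. Discard the $O(1/\epsilon)$ indices with $\mathbb E|U_j|^2>\epsilon$, and define $\psi',\sigma',\rho',\chi'$ using the remaining indices. At least $r/2$ variables of large entropy remain, so (8) holds for $\psi'$, and $\sigma'\gg1$. If $\sigma\to\infty$, then $\sigma^2-\sigma'^2\ll\sigma$. In both cases $\lim\sigma'/\sigma>0$.

The remaining $U_j$ form an infinitesimal array, so $\rho'$ is infinitely divisible by Khinchin's theorem. It is a convolution factor of $\rho$. By the Lévy–Khinchin formula,
$$-\log|\chi'(z)|^2=Q(z)+o(|z|^2)\qquad(|z|\to\infty),$$
where $Q$ is the covariance form of the Gaussian factor of $\rho'$. (See [S, §§8–9] for both facts.)

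Suppose that $Q$ is degenerate. Then it vanishes at some $(y,n)\ne0$ with $n\in\mathcal N$. Put $\xi=n\omega+y/\sigma$. For integers $m\to\infty$,
$$\lim_J\psi'(m\xi)\le-\log|\chi'(my,mn)|^2=o(m^2).$$
If $\lim|\xi|>0$, a positive proportion of $\xi,2\xi,\dots,L\xi$ are $1$-separated, which contradicts (8) for large $L$. If $\lim\xi=0$, then $n=0$ and $y\ne0$. In that case (7), applied to $\psi'$, gives $\lim\psi'(m\xi)\gg m^2$, again a contradiction. So $Q$ is nondegenerate.

*Step 4: inversion.* It follows that $\chi$ has Gaussian decay and that $\rho$ has an everywhere positive density $F$. Apply Fourier inversion to $\Phi$, use (9)–(11) and $w/\sigma\to0$, and then let $L,\Lambda\to\infty$. This gives the asserted convergence along the ultrafilter, and hence along a subsequence, with
$$\Theta(\theta)=\frac1{2\pi}\sum_{n\in\mathcal N}e^{-in\theta}\int\chi(y,n)\,dy.$$
If $\mathcal N=\{0\}$, then $\Theta=F(0)>0$. Otherwise Poisson summation gives $\Theta(\theta)=2\pi\sum_mF(0,\theta+2\pi m)>0$. ∎

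## 4. Positivity

Fix $\mathcal A$ and $\beta$ as in Theorem 4, and fix $\kappa_1>\kappa(\beta)$.

**Lemma 8.** *Let $x\to\infty$ through a sequence. For each $x$ take $A\in\mathcal A$, reals $t,\theta$, and a prime measure $\mu$ with $\|\mu\|\ge\kappa_1J^{2/3}$. Put $\nu=e^{-\|\mu\|}\operatorname{Exp}\mu$. Then for every fixed continuous $2\pi$-periodic $\Theta\ge0$,*
$$\liminf\int(A*\nu)(v)\,\Theta(\theta-tv)\,dv\ge0.$$

*Proof.* We may pass to subsequences freely. Assume that each $D_n=\int(1-\cos ntv)\,d\mu(v)$ converges in $[0,\infty]$. Since $\sqrt{D_n}$ is subadditive in $n$, the $n$ with a finite limit form a subgroup $q\mathbb Z$. For all other $n$ we have $|\hat\nu(nt)|=e^{-D_n}\to0$.

Approximate $\Theta$ by trigonometric polynomials. If $q=0$, we may replace $\Theta$ by its mean, and the lemma follows. If $q\ge1$, we may replace $\Theta$ by its average over translations by multiples of $2\pi/q$. This average is a non-negative function of $q\theta$. After replacing $(t,\theta)$ by $(qt,q\theta)$, we may therefore assume that $D_1=O(1)$.

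Assume also that $A$ converges in $L^1$ and that $|t|\to t_0\in[0,\infty]$. Consider $\int A(v)\Theta(\theta'-tv)\,dv$. If $t_0=0$, it equals $\Theta(\theta')\int A+o(1)$. If $t_0=\infty$, it equals $\bar\Theta\int A+o(1)$, by the Riemann–Lebesgue lemma. Both estimates are uniform in $\theta'$, so integrating against $\nu$ settles these cases.

Now let $0<t_0<\infty$, and let $\mu_1$ be the restriction of $\mu$ to $|\alpha|\le J^{-1/6}$. Since $D_1=O(1)$,
$$\|\mu_1\|\ge K:=\kappa_1J^{2/3}-O(J^{1/3}).$$
By (5), $\mu\{|\alpha|\le a\}\le2aJ/\pi+O(1)$ uniformly in $a$. Hence
$$\int\alpha^2d\mu_1\ge\int_0^{\pi K/2J}2a\Big(K-\frac{2aJ}\pi-O(1)\Big)da=\frac{\pi^2\kappa_1^3}{12}+o(1).$$

Fix $\beta'$ with $\beta<\beta'<\pi^2\kappa_1^3/12$. Let $\mu_2\le\mu_1$ be the multiple of $\mu_1$ with $\int\alpha^2d\mu_2=\beta'$. Then $\nu$ is the convolution of $e^{-\|\mu_2\|}\operatorname{Exp}\mu_2$ with a probability measure. By (6), our integral is $o(1)$ plus an average over $\theta'$ of
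$$\int A(v)(\Theta*\gamma_{\beta'})(\theta'-tv)\,dv=\big(\Theta*H_A(\beta',t,\cdot)\big)(\theta')\ge0.\qquad∎$$

Let $\mathcal U_h$ be the uniform probability measure on $[0,h]$. Take $A\in\mathcal A$ and a prime measure $\mu_0$ supported in $[0,Y]$, where $Y\ge J^2$ and $\|\mu_0\|\ge\kappa_1J^{2/3}$. Set
$$V=J^2Y,\qquad M=\lceil J^2\rceil,\qquad R=MV,$$
$$W_0=e^{-\|\mu_0\|}A*\operatorname{Exp}\mu_0*\mathcal U_{u^{-3}},\qquad W=W_01_{[0,V]}.$$
By (4), $\|W-W_0\|_1=o(1)$ and $\|W-W_0\|_\infty\ll u^{-4}$. So $\|W\|_1\ll1$, $\|W\|_\infty\ll1$ and $\int W\gg1$. Lemma 8 is uniform in $\theta$, so it also holds with $W$ in place of $A*\nu$.

Call a measurable $g:[0,1)\to[0,1]$ *regular* if, on each interval $[i/M,(i+1)/M)$, it either vanishes or has integral at least $1/(JM)$.

**Proposition 9.** *Fix $\eta\in(0,1)$. The following holds for all large $x$, uniformly in the data above. If $1\le k\le J^2$, the functions $g_1,\dots,g_k$ are regular, $G=g_1*\dots*g_k$, and $s\in\mathbb R$, then*
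$$\int W(v)\,G(s-v/R)\,dv\ge-\|W\|_1B_k,\qquad\text{where }B_k=k\prod_{\sqrt J\le r<k}\frac\eta{\sqrt r}.$$

*Proof.* Suppose that this fails along a sequence $x\to\infty$. Since $G\le1$, we must have $k>\sqrt J$, and in particular $G$ is continuous. Only the values of $G$ on $[s-1/M,s]$ occur, so $G(s_0)>B_k$ for some $s_0$ in this interval.

We use Cramér's exponential tilting. The point $s_0$ is interior to the support of $G$. So there is a real $\tau$ such that the probability densities proportional to $g_j(v)e^{\tau v}$ have means $m_j$ with $\sum m_j=s_0$. Write these densities as
$$F_j(v)=g_j(v)e^{\tau(v-m_j)}/a_j,$$
ordered so that $a_1\ge\dots\ge a_k$. Let $X_j+m_j$ be independent with densities $F_j$, and let $\Phi$ be the density of $\sum X_j$. Then
$$G(s_0+w)=a_1\cdots a_k\,e^{-\tau w}\Phi(w).\tag{12}$$

*Many entropies are large.* Since $g_j\le1$, the entropy of $X_j$ is at least $\log a_j$. It is at most $0$, so $a_j\le1$. Whenever $\sum v_j=s_0$, some $j$ has $\tau(v_j-m_j)\le0$, and then $F_j(v_j)\le1/a_j$. Integrating over the other variables gives $\Phi(0)\le\sum_j1/a_j$. Hence
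$$B_k<G(s_0)\le k\,a_1\cdots a_{k-1}.$$
It follows that $a_r>\eta/\sqrt r$ for some $r\in[\sqrt J,k)$. So $X_1,\dots,X_r$ all have entropy at least $\log(\eta/\sqrt r)$.

*The tilt is small.* Suppose that $\tau\ne0$, and put $b=|\tau|a_1$. The variable $Z=\tau X_1$ has mean zero and density at most $e^z/b$. Thus
$$\log b=\mathbb E(\log b-Z)\le\int_0^\infty\mathbb P(Z\le\log b-v)\,dv\le1.$$
So $|\tau|\le e/a_1\le eJ/\eta=o(M)$. By regularity, $F_j\le2JM\le J^4$ for all $j$.

Proposition 7 therefore applies. Together with (12), it gives along a subsequence
$$G(s-v/R)=\frac{a_1\cdots a_k}\sigma\big(\Theta(\theta-tv)+o(1)\big)\qquad(0\le v\le V),$$
for suitable $t,\theta$ and a fixed continuous periodic $\Theta>0$. Apply Lemma 8 to $\Theta-\min\Theta$. We find that the integral in the proposition is at least
$$\frac{a_1\cdots a_k}\sigma\Big(\min\Theta\int W-o(1)\Big)>0,$$
a contradiction. ∎

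## 5. Proof of Theorem 4

Fix $\kappa(\beta)<\kappa_1<\kappa_2<\kappa$. If $\|\mu\|\le\kappa_2J^{2/3}$, the result follows from (3).

Otherwise let $Y$ be minimal with $\mu([0,Y])\ge\kappa_1J^{2/3}$, and let $\mu_0=\mu|_{[0,Y]}$. Then $K=\|\mu_0\|=\kappa_1J^{2/3}+O(1)$. Both $\mu_0$ and $\mu-\mu_0$ have mass $\gg J^{2/3}$. By Mertens' theorem, both $Y$ and $u/Y$ exceed every fixed power of $J$. In the notation of Section 4, the quantity to be bounded is
$$\mathcal I=e^K\big(W_0*\operatorname{Exp}(\mu-\mu_0)\big)(u).$$

**Smoothing.** Put $\tilde\mu=(\mu-\mu_0)*\mathcal U_{u^{-8}}$. Replacing $\mu-\mu_0$ by $\tilde\mu$ moves mass in the $k$th convolution power by at most $ku^{-8}$. The function $W_0$ is $O(u^3)$-Lipschitz, and $e^{\|\mu\|}\ll u^2$. Hence
$$\mathcal I=e^K(W*\operatorname{Exp}\tilde\mu)(u)+O(u^{-2}).$$
The measure $\tilde\mu$ is supported in $[Y,u+1]$. By the Brun–Titchmarsh inequality it has density at most $C_0/v$, with $C_0$ absolute.

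**Localisation.** For each integer $1\le i\le u$, write the density of $\tilde\mu$ on $[iR,(i+1)R)$ as
$$\frac{C_0}{iR}\,g_i(v/R-i),\qquad0\le g_i\le1.$$
Make $g_i$ regular by setting it to zero on each subinterval $[l/M,(l+1)/M)$ where its integral is less than $1/(JM)$. Let $\mu_i$ be the resulting measure, and put $\mu^\flat=\tilde\mu-\sum_{i\ge1}\mu_i\ge0$. Then
$$\|\mu^\flat\|\ll\log(R/Y)+\sum_{i\le u}\frac1{iJ}\ll\log J.$$
So $\nu^\flat=\operatorname{Exp}\mu^\flat$ has mass $J^{O(1)}$, and by (2) the measure $v\nu^\flat$ has density at most $J^{O(1)}$. Now expand
$$W*\operatorname{Exp}\tilde\mu=\sum_{k\ge0}\frac1{k!}\sum_{1\le i_1,\dots,i_k\le u}W*\mu_{i_1}*\dots*\mu_{i_k}*\nu^\flat$$
and evaluate at $u$.

The term $k=0$ is $O(J^{O(1)}/u)$, because $V\le u/2$. The terms $k>J^2$ total $O(u^{-2})$, because $\|\tilde\mu\|\ll J$.

Let $1\le k\le J^2$, and write $I=i_1+\dots+i_k$. The function $W*\mu_{i_1}*\dots*\mu_{i_k}$ vanishes outside $[RI,R(I+k+1)]$. By Proposition 9 it is everywhere at least
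$$-\frac{\|W\|_1B_kC_0^k}{R\,i_1\cdots i_k}.$$
So the $k$th term is at least $-\|W\|_1B_kC_0^kS_k/(k!\,R)$, where
$$S_k=\sum_{i_1,\dots,i_k}\frac{\nu^\flat\{v:\ 0\le u-v-RI\le(k+1)R\}}{i_1\cdots i_k}.$$

On the set in the numerator, $1\le2(v+Ri_1+\dots+Ri_k)/u$. Insert this factor. For the term $v$, use the density bound for $v\nu^\flat$. For the term $Ri_j$, cancel $i_j$, and note that $i_j$ takes at most $k+2$ values once the other variables are fixed. Since $\sum_{i\le u}1/i\le2J$, this gives
$$S_k\le J^{O(1)}(2J)^kR/u.$$

**Summation.** We have $B_k\le\exp(O_\eta(\sqrt J\log J))\,\eta^k/\sqrt{k!}$. Also, for $z>0$,
$$\sum_k\frac{z^k}{k!^{3/2}}\le\Big(\sum_k\frac{z^{2k/3}}{k!}\Big)^{3/2}=\exp\big(\tfrac32z^{2/3}\big).$$
Taking $z=2C_0\eta J$, we conclude that
$$\mathcal I\ge-u^{-1}\exp\Big(\big(\kappa_1+\tfrac32(2C_0\eta)^{2/3}+o(1)\big)J^{2/3}\Big).$$
Choosing $\eta$ small proves the theorem. ∎

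## 6. Multiplicative functions, and the proof of Theorem 5

Let $h$ be multiplicative with $|h(n)|\le d(n)$. Define
$$\mu_h=\sum_{p\le x}\frac{h(p)}p\Delta_{\log p},\qquad E_p=\Big(\sum_{k\ge0}\frac{h(p^k)}{p^k}\Delta_{k\log p}\Big)*\operatorname{Exp}\Big(-\frac{h(p)}p\Delta_{\log p}\Big).$$
The norm $\|E\|_*=\int e^{v/4}d|E|$ is submultiplicative, and $\|E_p-\Delta_0\|_*\ll p^{-3/2}$. So the convolution $E_h$ of all the $E_p$ converges, with $\|E_h\|_*\ll1$, and
$$\sum_n\frac{h(n)}nA(v-\log n)=(A*E_h*\operatorname{Exp}\mu_h)(v)\qquad(v\le u).\tag{13}$$
If $h(p)=0$ for $p>x$, this holds for all $v$.

Call $h$ *good* if in addition it is real, with $h(p)\ge0$ and $\sum_kh(p^k)p^{-k}\ge1$ for all $p$. Then $\mu_h$ is a prime measure and $\int dE_h\gg1$. The $E_h$ are supported on $\{\log n\}$ and bounded in $\|\cdot\|_*$, so they are relatively compact in total variation. Hence, for a fixed kernel $A$, the family $\{A*E_h: h\text{ good}\}$ is admissible.

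*Proof of Theorem 5.* Choose $t>0$ and $\theta$ with $H_A(\beta,t,\theta)<0$. A suitable multiple $0\le\Theta\le1$ of a Fejér kernel then satisfies
$$\int A(v)(\Theta*\gamma_\beta)(\theta-tv)\,dv=-c_1<0.$$
Put
$$a=\Big(\frac{3\pi\beta}{DJ}\Big)^{1/3},\qquad\mathcal P_0=\{J<p\le e^{u/J^2}:\ |\alpha(\log p)|\le a\},\qquad h=h_{\mathcal P_0}.$$
By (5),
$$K:=\|\mu_h\|=\frac{DaJ}\pi+O(1)=\Big(\frac{3D^2\beta}{\pi^2}\Big)^{1/3}J^{2/3}+O(1),\qquad\int\alpha^2d\mu_h=\beta+o(1).$$

Let $W=A*E_h*\operatorname{Exp}\mu_h$. Since $\|E_h-\Delta_0\|=o(1)$, (6) gives
$$\int W(v)\Theta(\theta+m-tv)\,dv=-(c_1+o(1))e^K.$$
By (4), both $W(u)$ and $\int_{u/2}^\infty|W|$ are $O(u^{-2})$. Writing $W_-=\max(-W,0)$, we deduce that $\int_0^{u/2}W_-\gg e^K$.

As in [GS], we use large primes to pick out the negative values. Let
$$\mathcal P=\mathcal P_0\cup\{\sqrt x<p\le x:\ W(u-\log p)<0\}.$$
The sum in the theorem equals
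$$W(u)-D\sum_{\sqrt x<p\le x}\frac{W_-(u-\log p)}p.$$
The supremum and variation of $W_-$ on $[0,u]$ are $u^{O(1)}$. By the prime number theorem, the sum over $p$ is therefore
$$\int_0^{u/2}\frac{W_-(v)}{u-v}\,dv+O(u^{-2})\gg\frac{e^K}u.\qquad∎$$

## 7. Proofs of Theorems 1–3

Put $T_f(v)=L_f(e^v)$ and $T=T_\lambda$. By the prime number theorem, $T$ is a kernel with $\int T=\zeta(2)$. A completely multiplicative $f$ equals $\lambda*h$, where $h(p^k)=(1+f(p))f(p)^{k-1}$. So (13) gives
$$T_f=T*E_h*\operatorname{Exp}\mu_h\quad\text{on }[0,u].\tag{14}$$
If $f$ takes values in $[-1,1]$, then $h$ is good, since its Euler factors are $(p+1)/(p-f(p))\ge1$.

### Proof of Theorem 1

*The constants.* Suppose that $f(p)=-1$ for all but finitely many $p$. Then $T_f$ is a kernel with $\hat T_f(t)=F(1+it)/(it)$, so $\beta_f=\beta(T_f)$. For large $x$, (14) holds on all of $\mathbb R$, and it shows that
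$$\|T_f\|_1\ll e^{\|\mu_h\|}\ll\int T_f\tag{15}$$
uniformly in $f$. Hence $\beta_*<\infty$. If $f$ also takes values in $\{0,\pm1\}$, then $h\ge0$. So $T_f$ is a positive combination of translates of $T$, and $\beta_f\le\beta_\lambda$.

By [H], $T$ is a negative constant on some open interval containing a point $v_0$. By the decay of $T$, the bounded function $\sum_mT(v+2\pi m/t)$ is at most a negative constant near $v_0$, if $t>0$ is small. Hence $H_T(\beta,t,tv_0)<0$ for small $\beta$, and $\beta_\lambda>0$.

*Upper bounds for the minima.* Apply Theorem 5 with $D=2$ and $A=T_{f_0}$, where $f_0(p)=-1$ for all but finitely many $p$. For large $x$, the function $f=f_0*h_{\mathcal P}$ is completely multiplicative. It equals $1$ on $\mathcal P$ and agrees with $f_0$ at the other primes. The sum in Theorem 5 is $L_f(x)$.

For $\delta_0$ and $\delta_1$, take $f_0=\lambda$ and let $\beta\uparrow\beta_\lambda$. For $\delta$, take any $\beta<\beta_*$ and choose $f_0$ with $\beta_{f_0}>\beta$.

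*Lower bounds for the minima.* Let $b=\beta_*$ in the case of $\delta$, and $b=\beta_\lambda$ in the other two cases. Fix $\varepsilon>0$ and a large $z$. Given $f$, let $f_z$ agree with $f$ at primes $p\le z$ and equal $-1$ at the other primes. Put
$$A=T*E_h*\operatorname{Exp}(\mu_h|_{[0,\log z]}).$$
For fixed $z$, these kernels form an admissible family.

The kernel $A$ is $T_{f_z}$ convolved with the $E_p$ for $p>z$. So (15) gives $\|A-T_{f_z}\|_1\ll z^{-1/2}\int T_{f_z}$. On the other hand, $H_{T_{f_z}}(b+\varepsilon,t,\cdot)$ is non-negative with mean $\int T_{f_z}$, so
$$H_{T_{f_z}}(b+2\varepsilon,t,\theta)\ge(\min\gamma_\varepsilon)\int T_{f_z}.$$
Thus $\beta(A)\le b+2\varepsilon$ for all $f$, once $z$ is large in terms of $\varepsilon$.

Apply Theorem 4 with the prime measure $\mu_h|_{(\log z,u]}$. Since $T_f(v)=L_f(x)+O(u^{-3})$ on $[u-u^{-3},u]$, we obtain
$$L_f(x)\ge-u^{-1}\exp\big((\kappa(b+2\varepsilon)+o(1))J^{2/3}\big).$$
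Let $\varepsilon\to0$. ∎

### Proof of Theorem 2

(a) Let $A_1(v)=e^{-v}1_{v\ge0}$, so that $\tilde M_g(e^v)=\sum_ng(n)n^{-1}A_1(v-\log n)$. The functions
$$A^\pm(v)=\varepsilon A_1(v)\pm\big(A_1(v)-A_1(v-\log w)\big)$$
are kernels with integral $\varepsilon$. Apply Theorem 4 to the admissible families $A^\pm*E_g$, using (13). By Dirichlet's estimate for $\sum_{n\le y}d(n)$, removing the short average costs $O(u^{-2})$. This proves (1).

For the second assertion, let $A_2(v)=\tilde M_{1*\lambda}(e^v)=e^{-v}\lfloor e^{v/2}\rfloor$. Then $\int A_2=\zeta(2)=\int T$. Write $f=\lambda*h$, and argue in the same way with the kernels $(\varepsilon A_2\pm(T-A_2))*E_h$.

(b) At $t=\pi/\log w$ we have $|\widehat{A^+}(t)|\gg_w1$. The Fourier coefficients of a non-negative periodic function are bounded by its mean, so $e^{-\beta(A^+)/2}\ll_w\varepsilon$. Hence $\beta(A^+)\to\infty$ as $\varepsilon\to0$. Now apply Theorem 5 to $A^+$ with $D=1$. ∎

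### Proof of Theorem 3

Write $\mathbb D=\mathbb D(f,1;x)$. By [GM, Prop. 1.2], $L_f(x)\ll J(1+ue^{-\lambda_0\mathbb D^2})$. Since $ue^{-\lambda_0\mathbb D^2}\le u^{1-\lambda_0}(1+ue^{-\mathbb D^2})$, the upper bound follows.

For the lower bound we use the phase $\phi(\theta)=(e^{i\theta}-\lambda_0)/|e^{i\theta}-\lambda_0|$, which is extremal in the argument of [GM]. Let $b_j$ be the mean of $\operatorname{Re}(\phi(\theta)e^{-ij\theta})$. The definition of $\lambda_0$ gives $b_1-\lambda_0b_0=2-\lambda_0$, that is,
$$\lambda_0(1-b_0)=2-b_1\ge1.$$
So $b=1/(1-b_0)$ lies in $(0,1)$. Put $t=u^{b-1}$, and define
$$f_1(p)=\begin{cases}1,&p\le e^{1/t},\\ \phi(t\log p),&e^{1/t}<p\le e^{u/J^2},\\ -1,&p>e^{u/J^2}.\end{cases}$$
Let $W=T_{f_1}$. By (5), $\mathbb D(f_1,1;x)^2=J+O(\log J)$, and
$$|\hat W(t)|\asymp\exp\sum_p\frac{\operatorname{Re}\big((1+f_1(p))p^{-it}\big)}p=u^{2(1-b)+bb_1+o(1)}=u^{2-\lambda_0+o(1)}.$$
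By (4), it follows that $\int_0^{u/2}|W|\ge u^{2-\lambda_0+o(1)}$.

Now alter $f_1$ at the primes in $(\sqrt x,x]$. Choose unimodular $f(p)$ with $f(p)W(u-\log p)=\pm|W(u-\log p)|$, using the same sign for all $p$. This changes $\mathbb D^2$ by $O(1)$, and
$$L_f(x)=W(u)+\sum_{\sqrt x<p\le x}\frac{W(u-\log p)}p\pm\sum_{\sqrt x<p\le x}\frac{|W(u-\log p)|}p.$$
For one choice of sign, $|L_f(x)|$ is at least the last sum. By the prime number theorem, as in Section 6, that sum is at least $u^{1-\lambda_0+o(1)}$. Since $1+ue^{-\mathbb D^2}=J^{O(1)}$, the theorem follows. ∎
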